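\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\pa{\partial}\def\ro{\varrho}\def\ve{\varepsilon}\def\R{\mathbb R}
\def\les{\lesssim}\def\lea{\lessapprox}\def\la{\langle}\def\ra{\rangle}
\def\wh{\widehat}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Large Data Asymptotic Completeness for the Cubic Klein-Gordon Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper is about the large time behavior of real solutions of
\begin{equation}\label{kg}
\square v+v=-\beta v^3,\qquad \beta>0,\qquad \square=\pa_t^2-\pa_x^2 .
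\end{equation}
With $\ro=(t^2-x^2)^{1/2}$, a free wave behaves like $\ro^{-1/2}\re(Ae^{-i\ro})$, where $A=A(x/\ro)$. The cubic term has long range, and it changes this to
\begin{equation}\label{v0}
v_0=\ro^{-1/2}\re(Ae^{-i\phi}),\qquad \phi=\ro+\tfrac38\beta|A|^2\ln\ro ,
\end{equation}
with $v_0=0$ for $|x|\ge t$. Delort \cite{D} showed that small solutions have this form; see also \cite{LS2,HN1}. Conversely, Lindblad and Soffer \cite{LS1} constructed a solution for every $A=ae^{-ib}$, of any size, with $a$ and $b-\mathrm{const}$ real Schwartz functions. Small profiles of limited smoothness are treated in \cite{HN2}. As far as we know, it has remained open whether every large solution is of the form \eqref{v0}, or even decays like $t^{-1/2}$. We prove:

\begin{theorem}\label{main}
Let $\beta>0$. For every solution $v$ of \eqref{kg} with real Schwartz initial data, of any size, there is a unique complex Schwartz function $A$ such that, for $t\ge2$,
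\begin{equation}\label{asym}
t^{1/2}\|(v-v_0)(t)\|_{L^\infty}+\sum_{|\alpha|\le1}\|\pa^\alpha_{t,x}(v-v_0)(t)\|_{L^2}\le C\,\frac{\ln^2t}{t}.
\end{equation}
The map $(v,\pa_tv)|_{t=0}\mapsto A$ is a bijection from $\mathcal S(\R;\R)^2$ onto $\mathcal S(\R;\mathbb C)$.
\end{theorem}

\begin{remark}
Surjectivity is essentially the theorem of \cite{LS1}, and we prove it by their method. The new assertions are the asymptotics for all data and the injectivity. It follows that every nonzero solution decays at exactly the rate $t^{-1/2}$, and that the modified scattering operator is a bijection of Schwartz space.
\end{remark}
\begin{remark}
The sign of $\beta$ cannot be changed, since for $\beta<0$ there are stationary Schwartz solutions. We make no claim for data that only have finite energy. For defocusing powers larger than five, scattering in the energy space is due to Nakanishi \cite{N}.
\end{remark}
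\begin{remark}
The closest results concern the Schr\"odinger equation. Deift and Zhou found the large data asymptotics for the integrable cubic equation \cite{DZ1}, and for higher order perturbations with a small coupling constant \cite{DZ2}. Georgiev and Ozawa \cite{GO} obtain a form of completeness without integrability, assuming the decay $t^{-1/2}$; without this assumption they obtain $t^{-1/3}$. Wave operators for large data of limited regularity are constructed in \cite{KM,SW}.
\end{remark}

By scaling we take $\beta=1$. As in \cite{LS1}, put $t=\ro\cosh y$, $x=\ro\sinh y$ and $V=\ro^{1/2}v$. With $'=\pa_\ro$, $D=\ro^{-1}\pa_y$ and $\omega=(1-D^2)^{1/2}$, the equation becomes
\begin{equation}\label{pde}
\Psi(V)\equiv V''+\Big(\omega^2+\frac1{4\ro^2}\Big)V+\frac{V^3}{\ro}=0 .
\end{equation}
Constants may depend on the solution. We write $a\lea b$ if $a\les\ro^\ve b$ for every $\ve>0$.

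The proof improves the decay of $v$ in three stages. In Sections 2--4 we reach $\ro^{-1/3}$ by showing that the mass is almost conserved. This rests on an interaction Morawetz estimate of the type introduced in \cite{CGT,PV}. The idea of absorbing the sextic errors by $L^6$ and bilinear norms is due to Ifrim and Tataru \cite{IT}, who treat small data. In Section 5 the conservation laws of the sinh-Gordon equation reduce \eqref{pde} to a perturbed Schr\"odinger equation, and we reach $\ro^{-2/5}$. In Section 6 this is enough to follow the scattering data along the perturbed flow, as in \cite{DZ2}, and we reach $\ro^{-1/2}$. There we control the transmission coefficient first at complex energies, an idea taken from \cite{KVZ}. Section 7 completes the proof.

\section{The exterior region and the energy on hyperboloids}
By conservation of energy, $v$ is global, and it is a Schwartz function of $x$ at each time.

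\begin{lemma}\label{ext}
In $|x|\ge t-3$, $t\ge0$, all derivatives of $v$ are $O((1+t+|x|)^{-\infty})$.
\end{lemma}
\begin{proof}
It suffices to work in $x\ge t-3$. Let $r=x-t+4$. If $(\square+1)u=g$, then
$$\frac d{dt}\int r^{2N}(u_t^2+u_x^2+u^2)\,dx+2N\int r^{2N-1}u^2dx\le2\int r^{2N}gu_t\,dx .$$
For $u=v$ the cubic term goes into the energy with a good sign. Hence, for all $N$, we have $r^Nv,\,r^N\pa v\in L^\infty_tL^2_x$ and $r^Nv\in L^2_{t,x}$, and therefore $r^Nv\in L^4_tL^\infty_x$.

The same bounds follow by induction for $u=\Gamma^nv$, where $\Gamma$ stands for $\pa_t$, $\pa_x$ or $L=x\pa_t+t\pa_x$. Indeed $g=-3v^2u+g_1$, where $g_1$ is cubic in lower order terms, so that $r^Ng_1\in L^1_tL^2_x$. The term $v^2u$ is absorbed by Cauchy-Schwarz and Gronwall, since $rv^2\in L^2_tL^\infty_x$. Thus all $r^N\Gamma^nv$ are bounded.

Finally, with $\pa_\pm=\pa_t\pm\pa_x$,
$$v+v^3=-(t+x)^{-1}\big(2L+(t-x)\pa_-\big)\pa_-v .$$
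If all $r^N\Gamma^nv$ are $O(t^{-a})$, this shows by induction on $n$ that all are $O(t^{-a-1})$.
\end{proof}

We now multiply $v$ by a smooth function of $t-|x|$ that equals $0$ below $1$ and $1$ above $2$. Then $V$ is supported in $|y|\le\ln\ro$ and satisfies \eqref{pde} up to a term that is $O(\ro^{-\infty})$ with all its derivatives. This term is negligible in every estimate below, and we do not display it. Throughout, $\ro$ is large.

We shall also need \eqref{pde} with $V^3$ replaced by $\chi^2V^3$, where $0\le\chi(\ro)\le1$, and we allow this in the rest of the section. With norms in $y$, set
$$Z=V+i\omega^{-1}V',\qquad P=\ro^{-1}\|V\|_4^4,\qquad E=\tfrac12\|\omega Z\|^2+\tfrac14\chi^2P+\tfrac18\ro^{-2}\|V\|^2,$$
$$X=X_1+X_2,\qquad X_1=\tfrac12\la\omega(\omega-1)Z,Z\ra,\qquad X_2=\tfrac3{32}\ro^{-1}\|Z\|_4^4 .$$
Note that $\frac14\|DZ\|^2\le X_1\le\frac12\|DZ\|^2$, and that
\begin{equation}\label{en}
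E'=-\ro^{-1}\big(\|DV\|^2+\tfrac14\chi^2P\big)+\tfrac14(\chi^2)'P-\tfrac14\ro^{-3}\|V\|^2 .
\end{equation}

\begin{lemma}\label{osc}
We have $\ro^{-1/2}\|Z\|_\infty\les X^{1/3}$. With $\mathfrak r=(X^{2/3}+\ro^{-1})X$,
\begin{gather}
X_1',\ X_2'=O(\mathfrak r),\label{slow}\\
\tfrac14P=X_2+(O(X))'+O(\mathfrak r),\qquad \|DV\|^2=\tfrac12\|DZ\|^2+(O(X))'+O(\mathfrak r).\label{avg}
\end{gather}
If $\chi=1$, then $E$ is bounded and $\liminf_{\ro\to\infty}X=0$.
\end{lemma}
\begin{proof}
The first bound is $\|Z\|_\infty^3\les\|Z\|_4^2\|Z_y\|$. The equation reads
$$Z'=-i\omega Z+\mathcal N,\qquad \mathcal N=-i\omega^{-1}\big(\chi^2V^3/\ro+V/4\ro^2\big)-i\ro^{-1}D^2\omega^{-2}\im Z .$$
Since $\|D\mathcal N\|\les\mathfrak rX^{-1/2}$, both $X_1'$ and $(\int DZ\,\omega^{-1}DZ)'+2i\int(DZ)^2$ are $O(\mathfrak r)$. For $I_j=\ro^{-1}\int Z^j\bar Z^{4-j}$ we get $I_j'=-i(2j-4)I_j+O(\mathfrak r)$. Here we write $\omega-1=-D(\omega+1)^{-1}D$ and move one $D$ to the cubic factor. As $V=\re Z$, this gives \eqref{slow} and \eqref{avg}.

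Let $\chi=1$. By \eqref{en}, $E$ is bounded and $\int(\|DV\|^2+P)\,d\ro/\ro<\infty$. In the last identity of \eqref{avg} the error is also $O(P^{1/2}+\ro^{-1})$. So the mean of $\|DZ\|^2$ over $[T,2T]$ tends to zero. Finally $X_2\les\|Z\|^3\|DZ\|$.
\end{proof}

\section{A space-time estimate for solutions of small amplitude}
In this section norms are taken over $\R^2$, the variable $p=(\tau,\xi)$ is dual to $(t,x)$, and $s=p^2=\tau^2-\xi^2$. We identify a Fourier multiplier with its symbol. Fix a real $h\in C_0^\infty((0.99,1.01))$ equal to $1$ near $1$, and put
$$H=i\sgn(\tau)\,h(s),\qquad m=(1-h(s))/(1-s).$$

\begin{prop}\label{st}
Let $f\in C_0^\infty(\R^2)$ be real, with $|f|\le\ve$ and $|f(t,x)-f(t,x')|\le C_0|x-x'|^{1/6}$. Put
$$g=(\square+1)f+f^3,\qquad \mathcal D=\iint(f_t^2-f_x^2)^2-(f^2+\tfrac12f^4)^2,\qquad N_0=|\mathcal D|+\|g\|^2 .$$
If $\ve$ is small, depending on $C_0$, then, with constants depending only on $C_0$,
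$$\|f\|_6^6\les N_0,\qquad |\la Hf,f^3\ra|\les\ve^{1.9}N_0+\|mg\|N_0^{1/2}.$$
\end{prop}

Let $G=(\square+1)f$, $\Pi_+=1_{\tau>0}h(s)$ and $w=\Pi_+f$. Then $f=w+\bar w+z$ with $z=mG$. Put
$$b^2=\int\min((s-4)^2,1)\,|\wh{w^2}|^2dp,\qquad N=b^2+\|f\|_6^6+\|g\|^2,\qquad \ve_1=\ve^{0.95}.$$
Write $p=\sqrt{1+\sigma}\,(\cosh\theta,\sinh\theta)$ on $|\sigma|\le1/50$, $\tau>0$. Call a symbol \emph{regular} if all its derivatives in $(\sigma,\theta)$ are bounded. If a regular $\varphi$ is supported in $|\theta-\theta_0|\le1$, its kernel is a Lorentz transform of a Schwartz function with bounded seminorms. Together with the H\"older bound this gives
$$\|\varphi w\|_\infty\les\ve(\theta_0):=\min(\ve,e^{-|\theta_0|/6}),\qquad\text{and}\qquad\sum_j(1+|j|)^2\ve(j)\les\ve_1 .$$
Hence $|w|+|z|\les\ve_1$ and $\|G\|+\|z\|+\|\sigma w\|\les N^{1/2}$. With $F_3=w^3$ and $F_1=|w|^2w$,
\begin{equation}\label{cube}
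f^3=F_3+3F_1+3\bar F_1+\bar F_3+O_{L^2}(\ve_1^2N^{1/2}).
\end{equation}
Also $\|F_1\|=\|F_3\|=\|w\|_6^3\les N^{1/2}$, by the M.~Riesz theorem in $t$. Fix a small absolute constant $\delta>0$.

\begin{lemma}\label{bil}
{\rm(a)} If $\varphi_1,\varphi_2$ are regular and their supports are at distance at least $\delta$ in $\theta$, then $\|\varphi_1w\cdot\varphi_2w\|\les N^{1/2}$.

{\rm(b)} $\int_{s>0}s\,|\wh{|w|^2}|^2dp\les\ve_1^2N$.
\end{lemma}
\begin{proof}
Let a bilinear symbol $n(p,p')$ be regular in $p'$, uniformly for fixed $p$. Split $\theta'$ into unit intervals and expand in Fourier series in $(\sigma',\theta')$. The coefficients are bounded multipliers in $p$, so the operator maps $(u,w)$ to a function of norm $\les\ve_1\|u\|$. The same holds for $(u,\bar w)$ if $n$ is regular in $p'$ for fixed output frequency $p-p'$.

(a) Let $n=\varphi_1(p)\varphi_2(p')+\varphi_1(p')\varphi_2(p)$ and $q=p+p'$. When $\sigma=\sigma'=0$, the angles $\theta,\theta'$ are $\theta(q)\pm\operatorname{arccosh}(\frac12\sqrt{q^2})$. So there $n=n_0(q)$, with $n_0$ supported in $q^2\ge4+\delta^2$. The function $n-n_0(p+p')$ is regular in both variables and vanishes at $\sigma=\sigma'=0$. It is therefore $\sigma n_1+\sigma'n_2$ with $n_1,n_2$ regular. The term $n_0$ contributes $O(b)$ and the others $O(\ve_1\|\sigma w\|)$.

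(b) If $q=p-p'$ is timelike, then $\sqrt{q^2}\le1/50$, and
$$\sqrt{q^2}=(\sigma-\sigma')\,\frac{\sqrt{q^2}}{q\cdot(p+p')}$$
with the Minkowski product. For fixed $q$ the quotient is regular in $p'$, and also in $p$, uniformly in $q$. Apply the first paragraph to the terms with $\sigma$ and $\sigma'$ separately.
\end{proof}

Let $w^\flat=\sum_jw_j$ be a smooth truncation of $w$ to $|\sigma|\le\delta$, partitioned so that $w_j$ has spectrum in $|\theta-j\delta|\le\delta$. Since $\|w-w^\flat\|\les N^{1/2}$, replacing $w$ by $w^\flat$ in $F_1$ or $F_3$ costs $O_{L^2}(\ve_1^2N^{1/2})$.

\begin{lemma}\label{tri}
For $k=1,3$ we have $F_k=F_k^0+O_{L^2}(\ve_1N^{1/2})$, where $F_k^0$ is a sum of terms in the expansion in the $w_j$ whose three indices differ by at most $4$. The spectrum of $F^0_k$ lies in $\tau>0$, $|s-k^2|\les\delta$.
\end{lemma}
\begin{proof}
Name the indices of a term so that $|j|\ge|l|\ge|i|$, breaking ties by position. If $|j-i|\ge3$, sum over $j$ first. By Lemma \ref{bil}(a) the sum has norm $\les\ve(l\delta)N^{1/2}$; conjugating a factor does not change the modulus. For each $l$ there are $O(1+|l|)$ values of $i$. If $|j-i|\le2$ and $|l-i|\ge3$, bound the term by $\|w_j\|_\infty\|w_iw_l\|\les\ve(j\delta)N^{1/2}$. For each $j$ there are $O(1+|j|)$ such terms. The remaining terms form $F_k^0$.
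\end{proof}

\begin{proof}[Proof of Proposition \ref{st}]
\emph{Step 1: $N\les N_0$.} Put $\mathcal E=\ve_1N+\|g\|N^{1/2}$. By Lemma \ref{tri}, the functions $F_1,F_3,\bar F_1,\bar F_3$ are orthogonal up to $O(\ve_1N)$, and $\Pi_+F_1=F_1+O_{L^2}(\ve_1N^{1/2})$. With \eqref{cube} this gives, up to errors $O(\mathcal E)$,
\begin{equation}\label{six}
\|f\|_6^6=20\|w\|_6^6,\qquad \la w^2+\bar w^2,fG\ra=-8\|w\|_6^6,\qquad \la \Pi_+G,F_1\ra=-3\|w\|_6^6 .
\end{equation}

For complex $u$, integration by parts gives
$$\int(s-4)|\wh{u^2}|^2dp=-2\int s\,|\wh{|u|^2}|^2dp-4\re\la u(\square+1)u,u^2\ra .$$
Apply this to $u=e^{-\tau\cosh\alpha+\xi\sinh\alpha}w$ and integrate over $\alpha\in\R$. The proof of Lemma \ref{bil}(b) applies to $u$ with $\ve_1$ replaced by $\sum_j\ve(j)e^{-|j-\alpha|}$, whose norm in $L^2(d\alpha)$ is $O(\ve_1)$. The transforms of $u^2$ and $u(\square+1)u$ are those of $w^2$ and $w\,\Pi_+G$, multiplied by the same exponential. Let $\Lambda(s)=c\int e^{-2\sqrt s\cosh\alpha}d\alpha$, with $c$ chosen so that $\Lambda(4)=1$. Since $\|(\Lambda-1)w^2\|\les b$, we obtain from \eqref{six}
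\begin{equation}\label{cross}
\int(s-4)\Lambda|\wh{w^2}|^2dp\ge-4\re\la w\,\Pi_+G,\Lambda w^2\ra-C\ve_1^2N\ge12\|w\|_6^6-C\mathcal E .
\end{equation}

Next, $f_t^2-f_x^2-f^2=\frac12\square(f^2)-fG$, so
$$\mathcal D=\int\Big(\big|\tfrac12s\wh{f^2}+\wh{fG}\big|^2-s|\wh{f^2}|^2\Big)dp+\|f\|_6^6+O(\mathcal E).$$
Both $fG$ and $f^2-(w+\bar w)^2$ are $O_{L^2}(\ve_1N^{1/2})$. The spectra of $w^2$ and $|w|^2$ lie in $s>3$ and $s<3$ respectively. The integrand is nonnegative for $s\le0$. The region $0<s<3$ contributes at least $-C\mathcal E$, by Lemma \ref{bil}(b).

For $s\ge3$ put $\kappa(s)=(s-4)\Lambda(s)+\frac18\min((s-4)^2,1)$. As $\Lambda$ is decreasing, $\frac14s(s-4)\ge\kappa+\frac18(s-4)^2$. So the integrand is at least
$$\kappa|\wh{f^2}|^2+4\re\wh{f^2}\,\overline{\wh{fG}}-C|\wh{fG}|^2 .$$
Since $|\kappa|\les\min(|s-4|,1)$, we may replace $f^2$ here by $w^2+\bar w^2$, at the cost $O(\mathcal E)$. Now \eqref{six} and \eqref{cross} give
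$$\mathcal D\ge(24-32+20)\|w\|_6^6+\tfrac14b^2-C\mathcal E .$$
For small $\ve$ this implies $N\les N_0$.

\emph{Step 2: the second estimate.} We have $Hf=i(w-\bar w)$. Expand $f^3$ in powers of $z$. The terms without $z$ are multiples of $w^4$, $w^3\bar w$ and their conjugates, and they integrate to zero by the location of the spectra. The terms with two or more factors $z$ are $O(\ve_1^2N)$. What remains is $-6\im\iint(F_3+F_1)z$.

Insert $z=mg-mf^3$ and \eqref{cube}. The integrals of $F_3\,mF_3$ and $F_1\,mF_3$ vanish by the location of the spectra, and those of $F_k\,m\bar F_k$ are real. The integral of $F_1\,mF_1$ is $O(\ve_1^2N)$ by Lemma \ref{tri}, because $m$ vanishes near $s=1$. It remains to show that $\la mF_3,F_1\ra=O(\ve_1^2N)$.

Since $F_1^0$ is orthogonal to $mF_3$ and to $mF_3^0$, we may replace $F_3$ by $F_3^0$. We then replace $F_1$ by $\sum w_aw_{a'}\bar w_c$. Take a term of $F_3^0$ with indices near $j$, and measure angles from $j\delta$. It contributes only if, for both signs,
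$$e^{\pm\theta_a}+e^{\pm\theta_{a'}}=(1+O(\delta))(e^{\pm\theta_c}+3).$$
For given $j$ and $c$ this leaves $O(1)$ pairs $(a,a')$. It also forces $|\theta_a|,|\theta_{a'}|\ge1/10$: if $|\theta_a|<1/10$, then both $e^{\pm\theta_{a'}}$ would exceed $1$.

Expand $m(p_1+p_2+p_3)$ in a Fourier series in the three regular variables. Pair $w_a$ and $w_{a'}$ each with one factor of $F_3^0$, use Lemma \ref{bil}(a) twice, and put the last two factors in $L^\infty$. The result is $O(\ve(j\delta)\ve(c\delta)N)$, and we can sum over $j$ and $c$.
\end{proof}

\section{Almost conservation of mass and a first decay estimate}
\begin{prop}\label{first}
$X\lea\ro^{-1}$. In particular $|v|\lea\ro^{-1/3}$.
\end{prop}

\begin{lemma}\label{step}
Suppose that $T\le\ro_1\le\ro_2\le2T$ and $X\le\mu$ on $[\ro_1,\ro_2]$, where $\mu$ is small and $\mu\ge1/T$. Then
$$X(\ro_2)+\int_{\ro_1}^{\ro_2}X\,\frac{d\ro}\ro\le X(\ro_1)+C\big(\mu^{21/20}+T^{-1}\big).$$
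\end{lemma}

\begin{proof}[Proof of Proposition \ref{first}]
By Lemma \ref{osc} there is a large $T$ with $X(T)$ small. Take $\mu=C_1(X(T)+T^{-1})$ with $C_1$ large. By continuity and Lemma \ref{step}, $X\le\mu$ on $[T,2T]$. Gronwall's inequality in $\ro_1$, with $\ro_2=2T$, then gives
$$X(2T)\le\tfrac12X(T)+C(X(T)+T^{-1})^{21/20}+CT^{-1}.$$
Iterating this proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
\emph{Step 1: localization.} Let $L=\mu^{-3/5}$. Let $\chi=1$ on $[\ro_1,\ro_2]$ and $\chi=0$ outside $[\ro_1-L,\ro_2+L]$, with $\chi^{(j)}=O(L^{-j})$. Redefine $V$ outside $[\ro_1,\ro_2]$ by solving the equation with cubic term $\chi^2V^3$. By \eqref{slow}, $X_1$ and $X_2$ vary by $O(\mu^{16/15})$ on each of the two added intervals. So $X\le2\mu$ and $E\les1$ on the support of $\chi$.

Put $F=\chi V$ and $f=\ro^{-1/2}F\in C_0^\infty(\R^2)$. Then
$$(\square+1)f+f^3=g=\ro^{-1/2}G_0,\qquad G_0=2\chi'V'+\chi''V .$$
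Multiplication by $\ro^{1/2}$ identifies $L^2(dt\,dx)$ in the light cone with $L^2(d\ro\,dy)$. Thus $\|g\|^2\les\mu^{3/5}$. Also $|f|\les\mu^{1/3}$.

The flux of the Cartesian energy through a hyperboloid controls $\int V^2\cosh y\,dy$, and the variable coupling changes this flux by at most a bounded factor. Hence $|f|\les e^{-|y|/4}$. Since $E\les1$, $f$ is uniformly H\"older continuous of order $1/2$ in the metric $d\ro^2+\ro^2dy^2$. So a displacement $\ell\le1$ in $x$ changes $f$ by $O(\min((e^{|y|}\ell)^{1/2},e^{-|y|/4}))=O(\ell^{1/6})$.

To estimate $\mathcal D$, let $\mathfrak e,\mathfrak s=\frac12(f_\ro^2+(Df)^2)\pm(\frac12f^2+\frac14f^4)$ and $\mathfrak p=-f_\ro Df$. Then
$$\pa_\ro(\ro\mathfrak e)+\pa_y\mathfrak p=-\mathfrak s+\ro gf_\ro,\qquad \pa_\ro(\ro\mathfrak p)+\pa_y\mathfrak s=-\mathfrak p-gf_y .$$
Using $\|DF\|_{L^2_y}\les\mu^{1/2}$, we obtain
$$\frac d{d\ro}\iint_{y'<y}\ro\mathfrak e(y')\,\ro\mathfrak p(y)\,dy'dy=\int(\mathfrak e\mathfrak s-\mathfrak p^2)\ro\,dy+O\big(\mu^{1/2}(\ro^{-1}+\|G_0\|_{L^2_y})\big).$$
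Since $4(\mathfrak e\mathfrak s-\mathfrak p^2)$ is the integrand of $\mathcal D$, integration in $\ro$ gives $|\mathcal D|\les\mu^{1/2}$.

Let $\eta$ be dual to $y$, and let $\Pi$ be the projection to $|\eta|\le T$. Then $\|(1-\Pi)G_0\|\les(\mu/L)^{1/2}=\mu^{4/5}$. Differentiating the equation for $V$ gives
$$\|(\square+1)\Pi g\|\les L^{-3/2}+L^{-1/2}\mu^{2/3}\les\mu^{4/5}.$$
Both $m$ and $m/(1-s)$ are bounded, so $\|mg\|\les\mu^{4/5}$. Proposition \ref{st} now gives
\begin{equation}\label{Hf}
\|f^3\|\les\mu^{1/4},\qquad|\la Hf,f^3\ra|\les\mu^{21/20}.
\end{equation}

\emph{Step 2: the mass.} For fixed $\eta$ we have $\omega=(1+\eta^2/\ro^2)^{1/2}\ge1$ and $|\pa_\ro^j\omega|\les\omega\ro^{-j}$. By the Liouville-Green approximation \cite[Chs.~6, 10]{O}, the linear part of \eqref{pde} has a solution, even in $\eta$, of the form
$$e=\omega^{-1/2}e^{i\Phi}(1+e_*),\qquad\Phi'=\omega,\qquad|\pa_\ro^je_*|\les\ro^{-1-j},$$
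uniformly in $\eta$. It satisfies $\im(\bar ee')=1$. Regard $e$ and $\alpha=|e|^2$ as multipliers in $y$, and define
$$M=\tfrac12\|\bar eV'-\bar e'V\|^2=E-X_1-\tfrac14\chi^2P+O(\ro^{-1}),\qquad H_1V=\alpha V'-\tfrac12\alpha'V .$$
Then $M'=-\la H_1V,\chi^2V^3/\ro\ra$ and $H_1F=\chi H_1V+\chi'\alpha V$. With the inner product of $L^2(d\ro\,dy)$ this gives
\begin{equation}\label{mass}
\int(\chi^2)'M\,d\ro=\la H_1F-\chi'\alpha V,\,F^3/\ro\ra .
\end{equation}

On $[\ro_2,\ro_2+L]$ we have $E=E(\ro_2)+\frac14\int_{\ro_2}^\ro(\chi^2)'P+O(\mu^{16/15}+T^{-1})$ by \eqref{en}. By \eqref{avg} we may replace $P/4$ by $X_2(\ro_2)$, both in this integral and in the average of $M$ against $(\chi^2)'$, with an error $O(\mu^{16/15})$. The other interval is treated in the same way. So the left side of \eqref{mass} is
\begin{equation}\label{ends}
(E-X)(\ro_1)-(E-X)(\ro_2)+O(\mu^{16/15}+T^{-1}).
\end{equation}

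\emph{Step 3: comparison of $H_1$ and $H$.} Let $\Delta_\nu$ be the retarded minus the advanced inverse of $\square+\nu$. Its symbol is $-2\pi i\sgn(\tau)\delta(s-\nu)$. Hence $H=-\frac1{2\pi}\int h(\nu)\Delta_\nu\,d\nu$ and $\Delta_\nu(\square+1)f=(1-\nu)\Delta_\nu f$. In the light cone, for fixed $\eta$, the kernel of $\Delta_\nu$ is $\im K_\nu$, where
$$K_\nu(\ro,\ro')=\nu^{-1/2}e(\sqrt\nu\ro)\,\bar e(\sqrt\nu\ro').$$
Put $G=G_0-F^3/\ro$ and $d=\ro-\ro'$. Since $H_1e=ie$ and $F$ has compact support, Duhamel's formula gives $H_1F=\frac12\int\sgn(d)\re K_1\,G(\ro')\,d\ro'$. Therefore $H_1F-\ro^{1/2}Hf=BG$, where $B$ has the kernel
$$B(\ro,\ro')=\tfrac12\sgn(d)\re K_1-\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{h(\nu)\im K_\nu}{\nu-1}\,d\nu .$$
This kernel is real and antisymmetric, so $\la B(F^3/\ro),F^3/\ro\ra=0$. The right side of \eqref{mass} is thus
\begin{equation}\label{rest}
\la Hf,f^3\ra+\la BG_0-\chi'\alpha V,\,F^3/\ro\ra .
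\end{equation}

Let $\ro,\ro'\in[T/2,3T]$, $\xi=\eta/T$ and $k=\la\xi\ra$. As a function of $\nu$, $K_\nu$ equals $k^{-1}a(\nu)e^{i(d/k)\psi(\nu)}$, where $a$ and $\psi'$ have bounded derivatives and $\psi'\gtrsim1$. Hence
$$\mathrm{p.v.}\!\int\frac{h(\nu)K_\nu}{\nu-1}\,d\nu=i\pi\sgn(d)K_1+O\big(k^{-1}\la d/k\ra^{-\infty}\big).$$
It follows that $|B|\les k^{-1}\la d/k\ra^{-N}$ for all $N$, and $B$ is bounded on $L^2$.

Replacing $e$ by $e^{i\ro}$ turns $B$ into the multiplier $B_0=i(\tau-\sgn(\tau)h(\tau^2))/(1-\tau^2)$ in $\ro$. For $|\xi|\le1$ the two kernels differ by $O((\xi^2+T^{-1})\la d\ra^2)$, and both decay rapidly in $d$. So $\|B-B_0\|\les|\xi|+T^{-1/2}$. Also $\alpha=1+O(\xi^2+T^{-1})$ and $G_0=2(\chi'V)'-\chi''V$. Finally $2i\tau B_0-1$ is a bounded multiple of $1-\tau^2$, and $\|(\pa_\ro^2+1)\chi'\Pi V\|\les\mu^{4/5}$. Treating the part $1-\Pi$ as in Step 1, we conclude that
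$$\|BG_0-\chi'\alpha V\|\les\mu^{4/5}.$$

By \eqref{Hf}, the quantity \eqref{rest} is $O(\mu^{21/20})$. On the other hand, \eqref{en} and \eqref{avg} give
$$E(\ro_2)-E(\ro_1)\le-\int_{\ro_1}^{\ro_2}X\,\frac{d\ro}{\ro}+C\mu^{5/3}.$$
Comparison with \eqref{ends} proves the lemma.
\end{proof}

\section{Higher order energies and reduction to the Schr\"odinger equation}
In Sections 5 and 6 the letter $x$ denotes the arclength $\ro y$. Thus $D=\pa_x$, and norms are taken with respect to $dx$. Put $\dot v=\ro^{-1/2}V'$, $U=(v,Dv,\dot v)$ and $Y_k=\|D^kU\|^2$.

We compare with the sinh-Gordon equation $v_{tt}-v_{xx}+S(v)=0$, where
$$S(v)=6^{-1/2}\sinh(\sqrt6\,v)=v+v^3+O(v^5).$$
For each $l\ge0$ it has a conservation law $\pa_-p_l+\pa_+q_l=0$, even in $v$, of the following form \cite{DB}. The density $p_l$ is a polynomial in $\pa_+v,\pa_+^2v,\dots$ with quadratic part $(\pa_+^{l+1}v)^2$, and each of its monomials contains $2l+2$ derivatives. The flux $q_l$ is such a polynomial with $2l$ derivatives, whose coefficients are entire functions of $v$.

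\begin{lemma}\label{shg}
For $k\ge1$ the sinh-Gordon equation conserves a functional $Q_k=\frac12Y_k+Q_k^*$, where $\dot v=v_t$. Here $Q_k^*$ is a finite sum of integrals, each of an entire function of $v$ times $n\ge4$ components of $U$ carrying a total of $j$ derivatives, with
$$j\le2k-2,\qquad n+j\ge2k+2 .$$
For $k=1$ we may take $n=4$.
\end{lemma}
\begin{proof}
Add the $l$-th conserved quantity to its reflection. The quadratic part of the sum is a multiple of the free energy with the Fourier weight $\cosh((2l+1)\theta)/\cosh\theta$, where $\xi=\sinh\theta$. This weight is a polynomial of degree $l$ in $\xi^2$. So some combination with $l\le k$ has quadratic part $\frac12Y_k$.

Eliminating $v_{tt}$ by the equation produces nonlinear terms with two fewer derivatives. Thus each term of degree at least four either has $2k+2$ derivatives spread over at least four differentiated factors, or has at most $2k$ derivatives. After an integration by parts if necessary, it carries at most $2k-2$ derivatives on components of $U$.

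Now expand in the variables $v\pm i\la\pa_x\ra^{-1}v_t$. The part of degree $n$ has analytic symbols on the hyperplane $\sum\xi_i=0$. We claim that they vanish at the origin to order $2k+2-n$. This holds for $n=2$. For $n\ge4$, conservation expresses the product of such a symbol with $\sum\pm\la\xi_i\ra$ through the symbols of lower degree, which by induction vanish to order $2k+4-n$. Since $\sum\pm\la\xi_i\ra$ vanishes to order at most two on the hyperplane, the claim follows.

So the monomials of degree $n$ in $(v,v_t)$ with fewer than $2k+2-n$ derivatives in $x$ add up to zero, and we drop them. In a remaining monomial with $d$ derivatives in $x$, we may count $v_x$ either as a component of $U$ or as a derivative of $v$. In this way we arrange that $j=\min(d,2k-2)$.
\end{proof}

\begin{lemma}\label{freq}
We have $\|U\|_4^4\lea\ro^{-1}$ and $\|U\|_\infty\lea\ro^{-1/3}$. If $\|U\|_\infty\lea K=\ro^{-\kappa}$ with $\frac13\le\kappa\le\frac12$, then
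$$Y_k\lea K^{2k-2}\ro^{-1}\quad(k\ge1),\qquad\|D^jU\|_\infty\lea K^{j+1}\quad(j\ge0).$$
\end{lemma}
\begin{proof}
Evaluate $Q_k$ on the hyperboloids. Written in terms of $V$, $V'$ and $y$, a monomial of degree $n$ with $d$ derivatives has the explicit factor $\ro^{1-n/2-d}$. Therefore $Q_k'$ is the sum of two parts. The first comes from these factors; its quadratic part is at most $-kY_k/\ro$, and the rest is $\ro^{-1}$ times terms of the form $Q_k^*$. The second is
$$\big\la\delta Q_k/\delta\dot v,\ S(v)-v-v^3-v/4\ro^2\big\ra .$$

Let $k=1$. Since $\|Dv\|+\|(1-\omega^{-1})\dot v\|\les X^{1/2}$, we have $|Q_1^*|\les\|U\|_4^4\les X+X^{3/2}Y_1^{1/2}$. The second part of $Q_1'$ is $O((\|v\|_\infty^4+\ro^{-2})(Y_1+\|U\|_4^4))$, and $\|v\|_\infty^4\lea\ro^{-4/3}$. Hence
$$Q_1=(\tfrac12+o(1))Y_1+O(X),\qquad Q_1'\le-\tfrac32Q_1/\ro+CX/\ro .$$
So $Y_1+\|U\|_4^4\lea\ro^{-1}$, and $\|U\|_\infty^3\les\|U\|_4^2Y_1^{1/2}\lea\ro^{-1}$.

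Let $k\ge2$ and assume the bounds for smaller $k$. By the Gagliardo-Nirenberg inequality, a term with $n$ factors and $j$ derivatives is
$$\lea K^{n-2}\big(Y_{\lfloor j/2\rfloor}Y_{\lceil j/2\rceil}\big)^{1/2}\lea K^{n+j-4}\ro^{-1},$$
where $Y_0$ is to be read as $K^{-2}\|U\|_4^4$. Thus $|Q_k^*|\lea K^{2k-2}\ro^{-1}$. The second part of $Q_k'$ is $\lea K^4(Y_k+K^{2k-2}\ro^{-1})$. It follows that, for every $\ve>0$,
$$Q_k'\le-(2k-\tfrac12)Q_k/\ro+C_\ve K^{2k-2}\ro^{-2+\ve},$$
which gives the bound for $Y_k$. The last assertion follows by interpolating between $\|U\|_\infty$ and $Y_k$ with $k$ large.
\end{proof}

Let $Z_1=V+iV'$, so that $Z_1'=-iZ_1+i(D^2V-V^3/\ro-V/4\ro^2)$. We remove the nonresonant terms by setting
$$W=e^{i\ro}\Big(Z_1-\tfrac14D^2\bar Z_1+\tfrac1{32\ro}\big(6|Z_1|^2\bar Z_1-2Z_1^3+\bar Z_1^3\big)\Big).$$
Then
\begin{equation}\label{nls}
iW'+\tfrac12D^2W=\tfrac3{8\ro}|W|^2W+R .
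\end{equation}
Here $e^{-i\ro}\ro^{-1/2}R$ is a finite sum of terms of the form $\ro^{-l}$ times a monomial of odd degree $n$ in $v,\dot v$ with $d$ derivatives, where
\begin{equation}\label{wt}
n+d+2l\ge5 .
\end{equation}
Put $\Omega=(3/8\ro)^{1/2}W$ and $\tilde R=(3/8\ro)^{1/2}R$. Lemma \ref{freq} gives
\begin{equation}\label{Rb}
\|D^j\Omega\|_\infty\lea K^{j+1},\quad\|U\|_\infty\les\|\Omega\|_\infty+K^2\ro^{\ve},\quad\|\tilde R\|_\infty\lea K^5,\quad\|D^j\tilde R\|\lea K^{j+3}\ro^{-1/2}.
\end{equation}

\begin{lemma}\label{25}
$\|U\|_\infty\les\ro^{-2/5}$.
\end{lemma}
\begin{proof}
The equation $i\Omega_t+\frac12\Omega_{xx}=|\Omega|^2\Omega$ conserves \cite{FT}
$$I=\int|\Omega_{xx}|^2+6|\Omega|^2|\Omega_x|^2+\big((|\Omega|^2)_x\big)^2+2|\Omega|^6\,dx .$$
In terms of $W$ and $y$, the four terms are nonnegative and have the factors $\ro^{-4},\ro^{-3},\ro^{-3},\ro^{-2}$. By \eqref{Rb} with $K=\ro^{-1/3}$,
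$$I'+2I/\ro\lea I^{1/2}\big(\|D^2\tilde R\|+K^2\|\tilde R\|\big)\lea I^{1/2}\ro^{-13/6}.$$
Hence $I\les\ro^{-2}$. Finally $|\Omega|^5\les\int|\Omega|^3\,|(|\Omega|^2)_x|\,dx\les I$.
\end{proof}

\section{The scattering transform and the sharp decay}
\begin{prop}\label{sharp}
$|W|\les1$ and $|W_y|\lea\ro^{1/2-c}$, where $c=1/120$.
\end{prop}

The function $q=e^{ix^2/2\ro}\Omega$ is supported in $|x|\le\ro\ln\ro$. With $\pa_\ro$ now taken at fixed $x$, it satisfies $iq_\ro+\frac12q_{xx}=|q|^2q+F$, where $|F|=|\tilde R|$. By \eqref{Rb} and Lemma \ref{25},
\begin{equation}\label{Fb}
\|F\|_\infty\lea\ro^{-2},\qquad\|F\|\lea\ro^{-17/10},\qquad\|F\|_1\lea\ro^{-6/5}.
\end{equation}

For $z=\lambda+i\varkappa$ with $\varkappa\ge0$, consider the system
$$\psi_x=\begin{pmatrix}-iz&q\\\bar q&iz\end{pmatrix}\psi .$$
Let $\psi^-$ be the solution equal to $e^{-izx}(1,0)$ to the left of the support of $q$, and $\psi^+$ the one equal to $e^{izx}(0,1)$ to its right. Put
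$$a=\det(\psi^-,\psi^+),\qquad\gamma_-=\psi^-_2/\psi^-_1,\qquad\gamma_+=\psi^+_1/\psi^+_2,\qquad\ell=\ln|a| .$$
For real $z$, the reflection coefficient $r$ is defined by $\gamma_-=re^{2izx}$ to the right of the support.

We use the following standard facts \cite{FT}. We have $1-|r|^2=|a|^{-2}$, and $a\to1$ as $z\to\infty$. The unperturbed flow leaves $a$ and $\tilde r=re^{-2i\lambda^2\ro}$ constant. From $(|\psi_1|^2-|\psi_2|^2)_x=2\varkappa|\psi|^2$ we get $|\gamma_\pm|<1$, $|\psi_1^-e^{izx}|\ge1$, $|\psi_2^+e^{-izx}|\ge1$, and
\begin{equation}\label{sz}
\ell=2\varkappa\int\frac{|\gamma_\pm|^2}{1-|\gamma_\pm|^2}\,dx\qquad(\varkappa>0).
\end{equation}
Variation of constants gives
\begin{equation}\label{var}
\pa_\varkappa\ell=2\re\int\frac{\gamma_-\gamma_+}{1-\gamma_-\gamma_+}dx,\quad
|\pa_\ro\ell|\le\int|F|\frac{|\gamma_-|+|\gamma_+|}{|1-\gamma_-\gamma_+|}dx,\quad
|\pa_\ro\tilde r|\le\int|F||\psi^-|^2dx .
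\end{equation}

Suppose that $\|U\|_\infty\les K=\ro^{-\kappa}$ with $\frac25\le\kappa\le\frac12$. Put $K_1=K\ro^c$ and $k(x)=z+x/2\ro$.

\begin{lemma}\label{outer}
If $|k|\ge K_1/2$ at $x$ and at all points of the support to the left of $x$, then
$$\Big|e^{ix^2/2\ro}\gamma_-+\frac{\bar\Omega}{2ik}+\frac{\bar\Omega_x}{(2ik)^2}\Big|\lea\frac{K^3}{|k|^3}+\ro^{-10}.$$
In particular $|\gamma_-|\lea K/|k|+\ro^{-10}$. To the right of the support, $|\gamma_-|\les\ro^{-10}$. The same bounds for $|\gamma_+|$ hold with left and right exchanged.
\end{lemma}
\begin{proof}
The function $\Gamma=e^{ix^2/2\ro}\gamma_-$ solves $\Gamma_x=2ik\Gamma+\bar\Omega-\Omega\Gamma^2$. Truncate the formal solution in powers of $1/k$ after $N$ terms. The truncation vanishes outside the support. By \eqref{Rb} and $k_x\le K^2$, it solves the equation with an error $\lea K(K/|k|)^N$, whose integral is $O(\ro^{-10})$ for large $N$. Since $\im k\ge0$, the flow of the equation maps the unit disc holomorphically into itself, and so does not increase Poincar\'e distances. The truncation therefore differs from $\Gamma$ by $O(\ro^{-10})$.
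\end{proof}

\begin{lemma}\label{data}
Uniformly in $\ro$, we have $1\le|a|\les1$ for $\varkappa\ge0$, and
$$|\tilde r(\ro,\lambda)-\tilde r(\ro,\lambda')|\les|\lambda-\lambda'|^{1/13}+\ro^{-1/6}.$$
\end{lemma}
\begin{proof}
Take $K=\ro^{-2/5}$. Lemma \ref{outer} applies outside the interval $J=\{|x+2\ro\lambda|\le2\ro K_1\}$, whose length is $O(\ro^{0.61})$. In the first integral of \eqref{var}, the real part of the integrand is at least $-\frac12$ on $J$. Outside $J$ the integrand is $\lea K/|k|+\ro^{-10}$ on the support of $q$, and zero elsewhere. Thus
$$-\pa_\varkappa\ell\les\ro^{0.61}.$$
In the second integral the quotient is $O(\sum_\pm(d_\pm^{1/2}+d_\pm))$, where $d_\pm$ is the integrand in \eqref{sz}. So for $\varkappa\gtrsim\ro^{-4/5}$, by \eqref{Fb},
$$|\pa_\ro\ell|\les\|F\|(\ell/\varkappa)^{1/2}+\|F\|_\infty\ell/\varkappa\les\ro^{-7/6}(1+\ell).$$
Let $\ell_*(\ro)=1+\sup_\lambda\ell(\ro;\lambda+i\ro^{-4/5})$. The two inequalities give $\ell_*(\ro')\le(1+C\ro^{-1/6})\ell_*(\ro)$ for $\ro\le\ro'\le2\ro$. Hence $\ell_*$ is bounded. By the first inequality $\ell$ is bounded on the real axis, and by the maximum principle it is bounded in the half plane.

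For real $z=\lambda$, both $\psi^\pm$ are bounded outside $J$. This follows from Lemma \ref{outer}, the constancy of $|\psi_1|^2-|\psi_2|^2$, and the bound for $a$. We claim that
\begin{equation}\label{inner}
\int_J|\psi^-|^2dx\les|J| .
\end{equation}
Let $J=[x_-,x_+]$, let $\Phi(x,z)$ be the fundamental matrix with $\Phi(x_-,z)=I$, and put $T(z)=\Phi(x_+,z)$. Suppose that $|z-\lambda|\le1/|J|$ and $\im z\ge0$. Then $\gamma_-(x_-)$ and $\gamma_+(x_+)$ are small, and $T$ preserves the cone $|\psi_2|\le|\psi_1|$. Evaluating $a$ at $x_+$ shows that $|T_{11}+T_{12}\gamma_-(x_-)|\les|a|$, and by the cone property $\|T\|\les1$. By the symmetry $z\to\bar z$ this holds in the whole disc, so $\|\pa_zT(\lambda)\|\les|J|$. Since $T^{-1}\pa_zT=-i\sigma_3\int_J\Phi^*\Phi\,dx$ for real $z$, with $\sigma_3=\operatorname{diag}(1,-1)$, we get \eqref{inner}.

Now \eqref{Fb}, \eqref{var} and \eqref{inner} give $|\pa_\ro\tilde r|\les\ro^{-7/6}$. For $|\lambda|\le\ln\ro$, the identity $\pa_x\det(\psi^-,\pa_\lambda\psi^-)=2i\psi_1^-\psi_2^-$ gives $|\pa_\lambda\tilde r|\les\ro^2$. For $|\lambda|\ge\ln\ro$, Lemma \ref{outer} gives $|r|\les\ro^{-10}$. Comparing with an earlier time $\ro_0\le\ro$, we obtain
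$$|\tilde r(\ro,\lambda)-\tilde r(\ro,\lambda')|\les\ro_0^{-1/6}+\ro_0^2|\lambda-\lambda'| .$$
It remains to optimize in $\ro_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix $\ro$ and $x$, and put $\lambda_0=-x/2\ro$ and $\zeta=2\sqrt\ro\,(z-\lambda_0)$. Let $\mathbf M=(\psi^-/a,\psi^+)e^{izx\sigma_3}$ for $\im z>0$. Extend it by $\mathbf M(\bar z)=\sigma_1\overline{\mathbf M(z)}\sigma_1$, where $\sigma_1$ exchanges the two components. Then $\mathbf M$ is bounded in $z$ and has determinant one. On the real axis $\mathbf M_+=\mathbf M_-\mathbf V(\tilde r(\lambda)e^{-ix^2/2\ro})$, where
$$\mathbf V(r)=\begin{pmatrix}1-|r|^2&-\bar re^{-i\zeta^2/2}\\re^{i\zeta^2/2}&1\end{pmatrix}.$$

We use the parabolic cylinder solution of Its; see \cite{DMM}. For constant $r_0$ with $|r_0|<1$, it provides a bounded matrix $\mathbf M^0(\zeta)$ of determinant one, analytic off $\R$, with continuous boundary values and with jump $\mathbf V(r_0)$. On the positive imaginary axis,
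$$\mathbf M^0=\big(I+m_1\zeta^{-1}+m_2\zeta^{-2}+O(\zeta^{-3})\big)\zeta^{i\nu\sigma_3},\qquad\nu=-\tfrac1{2\pi}\ln(1-|r_0|^2),$$
with $m_1$ off-diagonal and $m_2$ diagonal. The bounds are uniform if $|r_0|$ stays away from $1$. By Lemma \ref{data} we may take $r_0=\tilde r(\lambda_0)e^{-ix^2/2\ro}$.

The function $(1+\gamma_-\gamma_+)/(1-\gamma_-\gamma_+)$ has positive real part in the upper half plane. On the real axis this real part is at least $|a|^{-2}\max(|\psi^-_1|^2,|\psi^+_2|^2)$. At $z=\lambda_0+id$ with $d\ge K_1$ the function is bounded, by Lemma \ref{outer}. Poisson's formula therefore gives
$$\int_{|\lambda-\lambda_0|\le d}\|\mathbf M_\pm\|^2d\lambda\les d,\qquad d\ge K_1 .$$

The matrix $\mathbf E=\mathbf M(\mathbf M^0)^{-1}$ is bounded, and its additive jump is $O(\|\mathbf M_-\|\,|\tilde r(\lambda)-\tilde r(\lambda_0)|)$. Put $z_j=\lambda_0+ijK_1$ for $j=1,2,3$. Cauchy's formula with one subtraction and Lemma \ref{data} give
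$$\|\mathbf E(z_j)-\mathbf E(z_1)\|\les\int\frac{K_1\|\mathbf M_-\|\,(|\lambda-\lambda_0|^{1/13}+\ro^{-1/6})}{K_1^2+|\lambda-\lambda_0|^2}\,d\lambda\les K_1^{1/13}+\ro^{-1/6}\les\ro^{-3c}.$$

At the points $z_j$, the diagonal entries of $\mathbf M$ and $\mathbf M^0$ are bounded above and below, and the other entries are $\lea\ro^{-c}$. For $\mathbf M$ this follows from Lemma \ref{outer} and $a=\psi_1^-\psi_2^+(1-\gamma_-\gamma_+)$. The same then holds for $\mathbf E(z_1)$. Take the quotient of the entries in the first column of $\mathbf M(z_j)=(\mathbf E(z_1)+O(\ro^{-3c}))\mathbf M^0(z_j)$. This gives
$$|\gamma_-(z_j)-c_0-c_1/\zeta_j|\lea\ro^{-3c},$$
where $c_0,c_1$ do not depend on $j$ and $|c_1|\les1$. Compare this with Lemma \ref{outer} at the three points $k=ijK_1$, and solve for the coefficients of $k^{-1}$ and $k^{-2}$. We obtain, for every $\ve>0$,
$$|\Omega|\les\ro^{-1/2}+K\ro^{-2c+\ve},\qquad|\Omega_x|\lea K^2\ro^{-c}.$$
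By \eqref{Rb}, we may therefore replace $\kappa$ by $\min(\frac12,\kappa+c)$. After finitely many steps $\kappa=\frac12$, and the two bounds are then the proposition.
\end{proof}

\section{The asymptotics, uniqueness and existence at infinity}
We return to norms in $y$.

\begin{lemma}\label{reg}
$\|(\cosh y)^N\pa_y^kZ_1\|\lea1$ for all $k$ and $N$.
\end{lemma}
\begin{proof}
Let $e_k$ be the infimum of the $e\ge0$ with $\|Z_1\|_{H^k}\les\ro^e$. By interpolation $e_k$ is convex in $k$, and by Lemma \ref{freq} $e_k\le k/2$. Hence $e_{k+j}\le e_k+j/2$. Since $Z_1$ is bounded, \eqref{wt} and the product estimates give
\begin{equation}\label{tame}
\|R\|_{H^k}\lea\ro^{e_k-2},\qquad\|W-e^{i\ro}Z_1\|_{H^k}\lea\ro^{e_k-1}.
\end{equation}

We show next that the linearized flow grows more slowly than any power of $\ro$. Related estimates, for a prescribed profile, appear in \cite{BV,KM,SW}. Put $s=\ln\ro$, $p=-\pa_y^2/2\ro$, $W_*=(3/8)^{1/2}W$ and $u=\pa_y^kW_*$. Then
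$$iu_s=pu+|W_*|^2u+2W_*\zeta+S,\qquad\zeta=\re(\bar W_*u),$$
where $S$ consists of a multiple of $\ro\,\pa_y^kR$ and products of lower derivatives. By Proposition \ref{sharp} and interpolation with \eqref{Rb}, the functions $\ro^{-1/2}W_y$, $\ro^{-1}W_{yy}$ and $i\pa_sW_*-|W_*|^2W_*$ tend to zero uniformly.

Let $\Lambda=1+2\sup|W_*|^2$, $J=(p+\Lambda)^{-1}$ and $0<\delta<1$, and put
$$\mathcal E=\la(p+\delta)Ju,u\ra+2\la J\zeta,\zeta\ra,\qquad\delta\|u\|^2\les\mathcal E\les\|u\|^2 .$$
The commutators of $J$, $J^{1/2}$ and $\ro^{-1/2}\pa_yJ$ with $W_*$ and $|W_*|^2$ are $o(1)$ in norm, and so is $[J,\bar W_*]p$. Also $J_s=pJ^2$ and $\zeta_s=\im(\bar W_*pu)+o(1)|u|+O(|S|)$. Up to $o(1)\|u\|^2+O(\|S\|\|u\|)$ we therefore have
$$\mathcal E_s=-(\Lambda-\delta)\|p^{1/2}Ju\|^2+2\|p^{1/2}J\zeta\|^2-4\delta\la\zeta,\im(\bar W_*Ju)\ra\le C\sqrt\delta\,\mathcal E .$$
Indeed, the first term dominates the second, and $\mathcal E\ge\delta\|J^{1/2}u\|^2+2\|J^{1/2}\zeta\|^2$. As $\delta$ is arbitrary, $\|S\|\lea\ro^e$ with $e\ge0$ implies $\|u\|\lea\ro^e$. If $e_{k-1}=0$, then $\|S\|\lea\ro^{e_k-1}+\ro^{e_k/2}$, and it follows that $e_k=0$.

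Now define $e_k$ in the same way with the weight $(\cosh y)^N$. It is convex and nondecreasing in $k$. It is at most $N$, because $|y|\le\ln\ro$ on the support. So it is a constant $e$. By \eqref{nls}, the weighted $L^2$ norm of $W$ has derivative $\lea\ro^{e-2}$. Hence $e=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Asymptotics.} By Lemma \ref{reg},
\begin{equation}\label{ode}
iW'=\tfrac3{8\ro}|W|^2W+R_1,\qquad R_1=R-\tfrac12D^2W,
\end{equation}
with $R_1\lea\ro^{-2}$ in every weighted Sobolev norm. So in these norms $|W|^2$ tends to a limit $\nu$, and then $We^{\frac38i\nu\ln\ro}$ tends to a limit $A$ with $|A|^2=\nu$, both with errors $\lea\ro^{-1}$. All derivatives of $A$ in $y$ decay faster than any exponential. This means that $A$ is a Schwartz function of $x/\ro=\sinh y$.

Inserting this information into $R_1$ gives $|R_1|\les\ro^{-2}\ln^2\ro\,(\cosh y)^{-N}$. Integrating \eqref{ode} once more, we get
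$$|V+iV'-Ae^{-i\phi}|+|DV|\les\ro^{-1}\ln^2\ro\,(\cosh y)^{-N}.$$
Since $t=\ro\cosh y$, it follows that $v-v_0$ and its first derivatives are $O(t^{-3/2}\ln^2t)$ for $t-|x|\ge2$. In the remaining region both $v$ and $v_0$ decay rapidly, by Lemma \ref{ext} and the decay of $A$. This proves \eqref{asym}. The function $A$ is determined by the behavior of $v$ along rays.

\emph{Injectivity.} Let two solutions have the same $A$, and let $e_k\in[-\infty,-1]$ be the infimum of the $e$ for which the difference of their $Z_1$ is $O(\ro^e)$ in $H^k$. Being convex, nondecreasing and bounded above, $e_k$ is a constant $e$. If $e$ is finite, the difference of the $R_1$ is $\lea\ro^{e-2}$. Integrating \eqref{ode} from infinity, first for $|W|^2$ and then for $We^{\frac38i\nu\ln\ro}$, gives $e\le e-1$. So $e=-\infty$.

With Lemma \ref{ext}, the difference of the solutions is therefore $O(t^{-\infty})$ in the energy norm. Both solutions are $O(t^{-1/2})$, so the energy inequality bounds this norm at time $t$ by $(t'/t)^C$ times its value at any later time $t'$. Letting $t'\to\infty$ shows that the solutions coincide.

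\emph{Surjectivity.} We follow \cite[Section 4]{LS1}, allowing complex $A$. Let $\mathcal T_j$ be the space of real finite sums of terms $B(y)\ro^{-l}\ln^i\!\ro\,e^{-in\phi}$ with $l\ge j$, $n$ odd and $B$ a Schwartz function of $\sinh y$. Call a term resonant if $n=\pm1$. We construct $V_j$, with $V_j-V_{j-1}\in\mathcal T_j$, such that $\Psi(V_j)$ lies in $\mathcal T_{j+1}$ and has no resonant term with $l=j+1$. The function $V_0=\re(Ae^{-i\phi})$ has this property.

Given $V_{j-1}$, first cancel the nonresonant terms of $\Psi(V_{j-1})$ with $l=j$ by dividing them by $1-n^2$. Next, adding $\re(B\ro^{-j}\ln^i\!\ro\,e^{-i\phi})$ changes the resonant terms with $l=j+1$ by
$$\re\Big(\big(2\sqrt{-1}\,jB+\tfrac32A\re(\bar AB)\big)\ro^{-j-1}\ln^i\!\ro\,e^{-i\phi}\Big)$$
and by terms with fewer logarithms. The map $B\mapsto\sqrt{-1}\,A\re(\bar AB)$ is nilpotent, so we can solve for $B$ and cancel these terms in order of decreasing $i$.

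Borel summation gives a smooth $v_\infty$ on $t\ge1$, supported in $|x|\le t$, which has this expansion. All its derivatives are $O(t^{-1/2})$, and it solves \eqref{kg} up to an error that is $O(t^{-\infty})$ with all derivatives. We solve for $u=v-v_\infty$ from $t=\infty$ in the norm
$$\sup_{t\ge T}t^N\|(u,u_t)\|_{H^k\times H^{k-1}} .$$
The term $3v_\infty^2u$ gives an operator of norm $C_k/N$, so the iteration contracts for large $N$ and $T$. By uniqueness for $k=1$, the solution does not depend on $k$ or $N$. It extends to all times by conservation of energy.

Finally, by finite speed of propagation, the energy of $v$ in $|x|\ge d$ at time $0$ is at most its energy in $|x|\ge2d/3$ at time $d/3$. There $v=u$, so this energy is $O(d^{-\infty})$. Interpolation with the $H^k$ bounds shows that the data are Schwartz functions. The profile of this solution is $A$.
\end{proof}

\end{document}
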